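\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\be}{\mathbf e}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Orth}{\mathrm O}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
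\numberwithin{equation}{section}

\begin{document}
\title{Hyperbolization of affine Lie algebras without modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sun, Wang and Williams proved that exactly $81$ affine Lie algebras extend to hyperbolic Borcherds--Kac--Moody (BKM) superalgebras whose super-denominators are automorphic products of singular weight on lattices $2U\oplus L$. We show that automorphy need not be assumed. The same $81$ algebras are the only ones that extend to a BKM superalgebra which has a Weyl vector and in which the super-multiplicity of a root $(n,\ell,m)$ depends only on $nm$ and $\ell$. This follows from an algebraic criterion for modularity, valid on every isotropic Lorentzian lattice of rank at least three. If a formal product is supported on a quadric, and its exponents depend only on norm, content and a residue class, then it is a holomorphic modular form of singular weight vanishing only on rational quadratic divisors. The criterion is a higher-rank analogue of Norton's conjecture on replicable functions.
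\end{abstract}
\maketitle

\section{Introduction}

The denominator of an affine Lie algebra is a Jacobi form, although no modular forms enter the definition of the algebra. Feingold and Frenkel \cite{FF83} began the search for a similar phenomenon in hyperbolic signature, and Borcherds \cite{Bor95,Bor98} found BKM algebras whose denominators are modular forms on $\Orth(l,2)$. In the best examples the form has the singular weight $l/2-1$.

Such automorphic products were classified on various families of lattices by Scheithauer \cite{Sch06} and by Driscoll-Spittler, Scheithauer and Wilhelm \cite{DSW23}. Sun, Wang and Williams \cite{SWW23} proved that exactly $81$ affine Lie algebras have a \emph{hyperbolization}. This is an extension to a BKM superalgebra whose super-denominator is a reflective Borcherds product of singular weight on a lattice $2U\oplus L$. In \cite{SWW26} they removed the reflectivity and positivity hypotheses of that work, and obtained $85$ affine Lie superalgebras and $27$ products. Li and Wang \cite{LW26} showed that there are only finitely many singular products on all lattices together.

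All of these results assume from the start that the denominator is modular. As is pointed out in \cite[Introduction]{SWW26}, no algebraic criterion for the modularity of a BKM algebra has been available. In this paper we prove such a criterion, and we use it to remove the automorphic hypothesis from the classification of hyperbolizations.

\subsection{Two algebraic conditions on a denominator}
Let $\Lambda$ be a lattice with a $\QQ$-valued bilinear form of signature $(l-1,1)$. Put $V=\Lambda\otimes\RR$, and fix one of the two open cones $\cC$ of vectors of negative norm. A \emph{multiplicity function} is a nonzero even function $\mu:\Lambda\setminus\{0\}\to\ZZ$ on whose support the norm is bounded above. The \emph{walls} $\lambda^\perp$, with $\lambda^2>0$ and $\mu(\lambda)\ne0$, are locally finite in $\cC$ and cut it into \emph{chambers}. Fix a chamber $W$ and write $\lambda>0$ if $(\lambda,W)<0$. For $\rho\in V$ we obtain a formal series
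\begin{equation}\label{eq:F}
F=e^\rho\prod_{\lambda>0}(1-e^\lambda)^{\mu(\lambda)}=\sum_s a(s)e^s.
\end{equation}
We consider two conditions.
\begin{itemize}
\item[(C)] \emph{The Casimir condition.} If $a(s)\neq0$, then $s^2=\rho^2$.
\item[(R)] \emph{Replicability.} There is an $N\ge1$ such that $\mu(t\lambda)=\mu(t\lambda')$ for all $t\geq1$ and all primitive $\lambda,\lambda'\in\Lambda$ with $\lambda^2=\lambda'^2$ and $\lambda\equiv\lambda' \bmod N\Lambda$.
\end{itemize}

Suppose that a BKM superalgebra has a \emph{Weyl vector}, that is, a $\rho\in V$ with $(\rho,\alpha)=-\alpha^2/2$ for all simple roots, the imaginary ones included. Then its super-denominator satisfies (C). Indeed, the exponents on the sum side are Weyl conjugates of vectors $\rho+\sum\alpha_i$ with pairwise orthogonal imaginary simple roots $\alpha_i$ (see \cite{Ray06}). Forms of singular weight also satisfy (C), with $\rho^2=0$. Condition (R) holds whenever \eqref{eq:F} is the expansion of a Borcherds product (Remark \ref{rem:necessary}).

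\subsection{Main results}
Let $L$ be an even positive-definite lattice of rank $r\geq1$, with dual $L'$. We write the vectors of $U\oplus L'$ as $(n,\ell,m)$, with norm $\ell^2-2nm$. Such a vector is positive if $m>0$, or $m=0$ and $n>0$, or $m=n=0$ and $\ell$ lies in a fixed generic half-space.

\begin{definition}\label{def}
Let $\fg$ be a direct sum of finite-dimensional simple Lie algebras and superalgebras $\mathfrak{osp}_{1|2n}$, of total rank $r$. A \emph{formal hyperbolization} of the untwisted affine algebra $\hat\fg$ is a BKM superalgebra $\cG$ with Cartan subalgebra $(U\oplus L)\otimes\RR$, finite-dimensional root spaces, and roots in $U\oplus L'$ ordered as above, such that:
\begin{itemize}
\item[(a)] the roots $(n,\ell,0)$ and their super-multiplicities are those of $\hat\fg$, the long roots of the $j$-th simple ideal having some norm $2/k_j$;
\item[(b)] $\cG$ has a Weyl vector or, more generally, its super-denominator satisfies (C) for some $\rho$;
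\item[(c)] the super-multiplicity of $(n,\ell,m)$ depends only on $nm$ and $\ell$.
\end{itemize}
The numbers $k_j$ are called the levels.
\end{definition}

Every hyperbolization in the sense of \cite{SWW23} is a formal hyperbolization. The definition asks for no convergence and no transformation law, and it does not prescribe the norm of $\rho$.

\begin{theorem}\label{MTH1}
The super-denominator of every formal hyperbolization is a holomorphic Borcherds product of singular weight on a lattice $2U\oplus L_0$. Consequently, exactly $81$ affine Lie algebras have a formal hyperbolization, namely those of \cite{SWW23}, with the same levels. If summands $\mathfrak{osp}_{1|2n}$ are allowed, then exactly the $85$ algebras of \cite{SWW26} occur.
\end{theorem}

The first assertion is the new one; the enumeration is then quoted from \cite{SWW23,SWW26}. We deduce it from a statement about power series.

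\begin{theorem}\label{MTH2}
Let $f:\ZZ\times L'\to\ZZ$ be a nonzero function which is even in $\ell$, depends only on $2n-\ell^2$ and $\ell+L$, and vanishes when $2n-\ell^2$ is sufficiently negative. Suppose that for some $\rho$ the product
$$
F=e^\rho\prod_{(n,\ell,m)>0}\big(1-e^{(n,\ell,m)}\big)^{f(nm,\ell)}
$$
satisfies {\rm(C)}. Then $\phi=\sum f(n,\ell)q^n\zeta^\ell$ is a weakly holomorphic Jacobi form of weight $0$ and index $L$ on $\SL_2(\ZZ)$. Moreover, $F$ is its Borcherds product, and $F$ is holomorphic of singular weight.
\end{theorem}

The main work goes into the following criterion, in which the lattice need not split a hyperbolic plane.

\begin{theorem}\label{MTH3}
Suppose that $l\geq3$ and that $\Lambda$ contains a nonzero isotropic vector. If the product \eqref{eq:F} satisfies {\rm(C)} and {\rm(R)}, then $\rho^2=0$, and $F$ is the Fourier expansion of a holomorphic modular form of weight $l/2-1$, with a multiplier system, for an arithmetic subgroup of $\Orth((U\oplus\Lambda)\otimes\QQ)$. All zeros of $F$ are simple and lie on rational quadratic divisors.
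\end{theorem}

The isotropy hypothesis is automatic if $l\geq5$ or if there is an affine subalgebra.

\begin{corollary}\label{cor}
\begin{enumerate}
\item In Theorem \ref{MTH3} one has $l\le20$ or $l=26$. Up to scalars and conjugation in $\Orth(l,2)$, only finitely many $F$ occur.
\item The root multiplicities of a symmetrizable hyperbolic Kac--Moody algebra with an affine subdiagram do not satisfy {\rm(R)} for any $N$. This applies to the Feingold--Frenkel algebra and to $E_{10}$.
\end{enumerate}
\end{corollary}

For $\Lambda=U$, $N=1$ and $F=T(\xi)-T(q)$, condition (R) is Norton's definition of a replicable function $T$. Norton \cite{Nor84} conjectured that, apart from trivial cases, such functions are Hauptmoduln. Cummins--Gannon \cite{CG97} and Carnahan \cite{Car10} proved results of this kind under further assumptions on the replicates. Theorem \ref{MTH3} is the analogue in rank $l\geq3$, with no assumption on how $\mu(t\lambda)$ depends on $t$. We make no claim in rank two.

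\subsection{Outline of the proof}
Borcherds \cite{Bor95,Bor96} observed that a denominator supported on the light cone solves the wave equation, and is therefore anti-invariant under the inversion in any quadric on which it vanishes. Wang and Williams \cite{WW23} used the same principle to prove reflectivity. Borcherds located his quadric from the known modularity of the exponents. Here the exponents are unknown, so convergence, the shape of the zeros and their existence all have to be proved.

Wall crossing shows that the Fourier--Jacobi coefficients of $F$ of positive index are theta series, up to powers of $q$. The first step, that a line meets a quadric at most twice, is in the spirit of the characterization of finite and affine root systems in \cite{AK25}. We then use relations between the coefficients of $\log F$. They are a weak form of the modular equations of \cite{CG97} and of the symmetries by which Heim and Murase \cite{HM15} recognize Borcherds products among modular forms. They force $\rho^2=0$ and give the continuation of $F$ to the tube domain.

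The central step shows that these relations make every curved component of the divisor invariant under a real Lorentz group, and hence a quadric. A growth estimate shows that a curved component exists. A single inversion, together with the translations, then generates an arithmetic group. For Theorem \ref{MTH2} we lower the level to one by an argument of Atkin--Lehner type.

\subsection{Outline of the paper}
Section \ref{sec:prelim} fixes notation and states the quoted results. Section \ref{sec:formal} treats the formal properties of $F$, and Section \ref{sec:conv} proves convergence. In Section \ref{sec:div} we determine the divisor and prove Theorem \ref{MTH3}. Theorems \ref{MTH2} and \ref{MTH1} are proved in Section \ref{sec:class}. Section \ref{sec:remarks} contains remarks and a question.

\section{Preliminaries}\label{sec:prelim}
Until the end of Section \ref{sec:div} we assume the hypotheses of Theorem \ref{MTH3}. We put $r=l-2$ and $S=\{s: a(s)\neq0\}$.

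\subsection{Lorentzian lattices}
Let $\be(x)=e^{2\pi ix}$. We regard $e^\lambda$ as the function $\be(-(\lambda,Z))$ of $Z=X+iY$ in the tube $\cT=V+i\cC$. Recall that $Z^2\neq0$ on $\cT$, and that $Z\mapsto Z/Z^2$ is an automorphism of $\cT$.

Let $\Gamma$ be the group of elements of $\SO(\Lambda)$ which preserve $\cC$ and are trivial modulo $N\Lambda$. It preserves $\mu$. We use the following standard facts. The rational rays are dense in $\partial\cC$, and they form finitely many $\Gamma$-orbits. By Borel density, every finite-index subgroup of $\Gamma$ acts irreducibly on $V$. In particular, if $x\in V$ and $gx-x$ is rational for all $g$ in such a subgroup, then $x$ is rational, being the unique solution of a rational linear system.

The \emph{content} of $\lambda\neq0$ is the largest integer $t$ with $\lambda\in t\Lambda$. Define
$$
P_\lambda(x)=\prod_{t\geq1}(1-x^t)^{\mu(t\lambda)}\quad(\lambda\text{ primitive}),\qquad
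b(\lambda)=\sum_{j\geq1,\ \lambda\in j\Lambda}\frac{\mu(\lambda/j)}{j}.
$$
Then $b$ also satisfies (R), and
\begin{equation}\label{eq:G}
G:=-\log(e^{-\rho}F)=\sum_{\lambda>0}b(\lambda)e^\lambda.
\end{equation}

If $\Lambda$ has index $d$ in $\Lambda_1$, then the extension of $\mu$ by zero satisfies (R) with modulus $Nd$. Indeed, two primitive vectors of $\Lambda_1$ which are congruent modulo $Nd\Lambda_1$ have the same order $k$ modulo $\Lambda$, and their $k$-th multiples are primitive in $\Lambda$ and congruent modulo $N\Lambda$. So we may enlarge $\Lambda$ freely. We may also multiply the bilinear form by a positive rational number and divide $Z$ by that number.

Given two distinct rational rays in $\partial\cC$, we can therefore arrange that $\Lambda=U\oplus L'$ with $L$ even, and that the rays are spanned by $\delta=(1,0,0)$ and $\delta'=(0,0,1)$. We call these \emph{adapted coordinates}. In them we write
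$$
Z=(\omega,-z,\tau),\qquad e^{(n,\ell,m)}=q^n\zeta^\ell\xi^m,\qquad q=\be(\tau),\quad \zeta^\ell=\be((\ell,z)),\quad \xi=\be(\omega).
$$
For $v\in NL$, the group $\Gamma$ contains the Eichler transformation
\begin{equation}\label{eq:Eichler}
T_v(n,\ell,m)=\big(n+(\ell,v)+mv^2/2,\ \ell+mv,\ m\big).
\end{equation}
For a prime $p\equiv1\bmod N$, condition (R) gives
\begin{equation}\label{eq:Hecke}
b(pn,\ell,m)=b(n,\ell,pm)\qquad\text{if }\ell\notin pL',
\end{equation}
because both vectors have the same content as $(n,\ell,m)$. Finally, let $y,w,y'$ be the imaginary parts of $\tau,z,\omega$. For $\lambda=(n,\ell,m)$ with $m\neq0$ we have
\begin{equation}\label{eq:height}
-(\lambda,Y)=m\Big(y'-\frac{w^2}{2y}\Big)+\frac{y}{2m}\Big(\big(\ell+mw/y\big)^2-\lambda^2\Big).
\end{equation}

\subsection{Jacobi forms}
For a rational matrix $\gamma=\mat abcd$ of determinant $D>0$, set
$$
(\varphi|_m\gamma)(\tau,z)=\be\Big(-\frac{mDcz^2}{2(c\tau+d)}\Big)\,\varphi\Big(\gamma\tau,\frac{Dz}{c\tau+d}\Big).
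$$
Then $(\varphi|_m\gamma)|_{mD}\gamma'=\varphi|_m(\gamma\gamma')$. A \emph{theta series of index $m>0$} is a series $\sum c(\ell)q^{\ell^2/2m}\zeta^\ell$, where $c$ is a periodic function on a lattice in $L\otimes\QQ$. By the theta transformation formula, the quotient of theta series of indices $m_1$ and $m_2$ is invariant under $|_{m_1-m_2}$ for a congruence subgroup of $\SL_2(\ZZ)$. This remains true for $m_2=0$ if the denominator is $\eta^r$.

\begin{lemma}\label{lem:indep}
Let $\varphi_c$, for finitely many real $c$, be meromorphic functions invariant under $|_m$ for a finite-index subgroup of $\SL_2(\ZZ)$. If $\sum_c q^{-c}\varphi_c=0$, then all $\varphi_c$ vanish.
\end{lemma}
\begin{proof}
Fix a generic $(\tau,z)$. The entire function $x\mapsto\sum_c\be(-cx)\varphi_c(\tau,z)$ vanishes on the orbit of $\tau$. This orbit accumulates at $0$, so the function is zero.
\end{proof}

\subsection{Quoted results}
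We use the following special case of a theorem of Benoist and Miquel, which builds on work of Raghunathan, Venkataramana and Oh.

\begin{theorem}[\cite{BM20}]\label{th:BM}
Let $l\geq3$. A discrete Zariski dense subgroup of $\SO(l,2)$ which contains a lattice in the unipotent radical of a proper parabolic subgroup is a lattice in $\SO(l,2)$.
\end{theorem}

Let $\phi=\sum f(n,\ell)q^n\zeta^\ell$ be a weakly holomorphic Jacobi form of weight $0$ and index $L$ with integral coefficients. For a suitable vector $\rho_\phi$, the product $\mathbf B(\phi)=e^{\rho_\phi}\prod(1-q^n\zeta^\ell\xi^m)^{f(nm,\ell)}$ is a meromorphic modular form of weight $f(0,0)/2$ on $2U\oplus L$ (see \cite{Bor98} and \cite[Theorem 4.2]{Gri18}).

\begin{theorem}[{\cite[Theorems 1.1--1.3]{SWW23}, \cite[Theorems 1.3, 1.4, 1.6, 1.7]{SWW26}}]\label{th:SWW}
Suppose that $\mathbf B(\phi)$ is holomorphic of singular weight and that the $q^0$-term of $\phi$ is not constant. Then this term is the adjoint supercharacter of one of $85$ Lie superalgebras with levels, $81$ of which are Lie algebras. Each of the $85$ occurs for a product which is the super-denominator of a BKM superalgebra with root lattice $U\oplus L'$.
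\end{theorem}

\section{Weyl chambers and the Weyl vector}\label{sec:formal}

\begin{lemma}\label{lem:wall}
If $\alpha$ is primitive and $\alpha^\perp$ is a wall, then $P_\alpha(x)=1\pm x^j$ for some $j\geq1$. For every chamber $W'$ there is a vector $\rho'\in S$ such that
$$
F=\pm e^{\rho'}\prod_{(\lambda,W')<0}(1-e^\lambda)^{\mu(\lambda)}.
$$
\end{lemma}
\begin{proof}
Suppose first that $\alpha>0$ defines a facet of $W$. Let $Y_0$ be a point of this facet which lies on no other wall, and write
\begin{equation}\label{eq:facet}
F=e^\rho P_\alpha(e^\alpha)F_\alpha.
\end{equation}
The factors of $F_\alpha$ have $(\lambda,Y_0)<0$. Hence $F_\alpha-1$ is supported on $(s,Y_0)<0$, with finitely many terms for each value of $(s,Y_0)$. It follows that $e^\rho P_\alpha(e^\alpha)$ is the part of $F$ on the hyperplane $(s-\rho,Y_0)=0$.

The line $\rho+\RR\alpha$ meets the quadric $s^2=\rho^2$ at most twice, so $P_\alpha=1+cx^j$ with $c\neq0$. As $P_\alpha$ is a finite product of integral powers of polynomials $1-x^t$, we have $c=\pm1$. Then $P_\alpha(e^\alpha)=ce^{j\alpha}P_{-\alpha}(e^{-\alpha})$. This gives the formula for the adjacent chamber, with $\rho'=\rho+j\alpha\in S$. Any chamber is reached by crossing finitely many facets, so both assertions follow by induction.
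\end{proof}

\begin{lemma}\label{lem:inv}
We have $gF=\pm F$ for $g\in\Gamma$. The differences of elements of $S$ span $V$, the vector $\rho$ is rational, and $S\subset\overline\cC$.
\end{lemma}
\begin{proof}
By \eqref{eq:G}, the span of $S-\rho$ contains the support of $\mu$. This support is $\Gamma$-stable, so it spans $V$. By Lemma \ref{lem:wall}, $gF=\pm e^\nu F$ for some $\nu\in V$. Both $F$ and $gF$ are supported on $s^2=\rho^2$, so $(s+\nu)^2=s^2$ for all $s\in S$. Thus $\nu$ is orthogonal to $S-\rho$, and $\nu=0$. In particular $g\rho-\rho\in\Lambda$ for all $g\in\Gamma$, so $\rho$ is rational.

If $s\in S$ is not in $\overline\cC$, then $(s,\delta)>0$ for some rational $\delta\in\partial\cC$. In adapted coordinates $s$ has $m<0$. By \eqref{eq:Eichler}, $(T_vs,Y)\to+\infty$ as $v\to\infty$, for any $Y\in W$. This is impossible, because $(\,\cdot\,,Y)\leq(\rho,Y)$ on $S$.
\end{proof}

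From now on we enlarge $\Lambda$ so that $\rho\in\Lambda$, and we write $\rho^2=-2\kappa$ with $\kappa\geq0$. In adapted coordinates let $F=\sum_{m\geq0}\psi_m\xi^m$. For $m>0$, condition (C) gives
$$
\psi_m=q^{\kappa/m}\sum_{\ell\in L'}a_m(\ell)q^{\ell^2/2m}\zeta^\ell.
$$
Since $T_vF=F$ for $v\in2NL$, the function $a_m$ is periodic. Thus $q^{-\kappa/m}\psi_m$ is a theta series of index $m$.

By \eqref{eq:height}, there is a chamber for which all vectors with $m>0$ in the support of $\mu$ are positive. Let $C$ be the least index with $\psi_C\neq0$. Lemma \ref{lem:wall} for this chamber gives
\begin{equation}\label{eq:FJ}
\sum_{m\geq1}\Phi_m\xi^m=-\log\Big(1+\sum_{j\geq1}\frac{\psi_{C+j}}{\psi_C}\xi^j\Big),\qquad
\Phi_m:=\sum_{n,\ell}b(n,\ell,m)q^n\zeta^\ell.
\end{equation}
Let $h\geq1$ be minimal with $\psi_{C+h}\neq0$. It exists by Lemma \ref{lem:inv}, and $\Phi_h=-\psi_{C+h}/\psi_C$.

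\begin{proposition}\label{prop:iso}
We have $\rho^2=0$.
\end{proposition}
\begin{proof}
Suppose that $\kappa>0$. Then $C>0$ and
$$
\psi_{C+j}/\psi_C=q^{-\kappa_j}\varphi_j,\qquad \kappa_j=\frac{\kappa j}{C(C+j)},
$$
where $\varphi_j$ is a quotient of theta series. By \eqref{eq:FJ} we may regard the $\Phi_m$ as meromorphic functions. Identities between their expansions are identities of functions, as one sees by clearing denominators.

Choose a prime $p\equiv1\bmod N$ with $hNL\not\subset pL'$, and put
$$
H(\tau,z)=\Phi_{ph}(\tau,z)-\frac1p\sum_{j=0}^{p-1}\Phi_h\Big(\frac{\tau+j}{p},z\Big).
$$
By \eqref{eq:Hecke}, only $\ell\in pL'$ occur in $H$. So $H$ is invariant under $z\mapsto z+v/p$ for $v\in L$.

On the other hand, \eqref{eq:FJ} expresses $H$ as a finite sum $\sum q^{-c}H_c$. Each $H_c$, and each of its translates by a rational vector, is invariant under $|_{ph}$ for a subgroup of finite index. Since $\kappa_j/j$ is strictly decreasing, the largest $c$ is $p\kappa_h$, and its coefficient is $\pm\varphi_h^p/p$. By Lemma \ref{lem:indep}, $\varphi_h^p$ is invariant under the translations by $v/p$.

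Each of these translations therefore multiplies $\Phi_h$ by a constant. So all $\ell$ occurring in $\Phi_h$ are congruent modulo $pL'$. But by \eqref{eq:Eichler} the set of these $\ell$ is stable under translation by $hNL$, a contradiction.
\end{proof}

\section{Convergence of replicable products}\label{sec:conv}
The set $S$ now lies in $\partial\cC$. In adapted coordinates $\psi_0=\sum_{n\geq0}a(n\delta)q^n$ is a formal power series, and the $\psi_m$ with $m>0$ are theta series. In the next two statements we suppose that $\psi_0\neq0$, and we put $u=1/\psi_0\in\CC((q))$.

Let $\Phi_{m,\ell}(q)=\sum_nb(n,\ell,m)q^n$. By \eqref{eq:FJ} with $C=0$, this is a polynomial in $u$ whose coefficients are holomorphic for $|q|<1$. For $m=Mh$ its degree is at most $M$. The coefficient of $u^M$ is $(-1)^M/M$ times the coefficient of $\zeta^\ell$ in $\psi_h^M$.

\begin{lemma}\label{lem:alg}
The series $u$ is algebraic over the field of meromorphic functions on $|q|<1$.
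\end{lemma}
\begin{proof}
Let $S_h$ be the set of $s\in S$ with last coordinate $h$, and write $\ell_s$ for the middle coordinate of a vector $s$. For $s,s'\in S_h$ we have $-2(s,s')=(s-s')^2=(\ell_s-\ell_{s'})^2$. Choose distinct $s_0,s_0+\beta\in S_h$ with $d=\beta^2$ minimal.

A sum of $M\geq3$ elements of $S_h$, not all equal, involves at least $M-1$ unequal pairs. So its norm is at most $-(M-1)d$. Equality requires that the summands be $s,\dots,s,s+\beta'$ with $\beta'^2=d$.

Let $t_0$ be the content of $h\ell_\beta$. Fix a positive multiple $\nu$ of $Nt_0$ with $\nu d/(2h)\in Nt_0\ZZ$. For a large integer $k$ put $j=1+\nu k$ and $M=k(2+\nu k)$, so that $j^2-1=\nu M$. The vectors
$$
\lambda=Ms_0+\beta,\qquad \lambda'=Ms_0+j\beta+\frac{\nu d(1-k)}{2h}\,\delta
$$
both have norm $-(M-1)d$ and last coordinate $Mh$, and they are congruent modulo $Nt_0\Lambda$.

For $n\in\ZZ$, the content of $\lambda'+n\delta$ divides $Mh$ and $M\ell_{s_0}+j\ell_\beta$. Hence it divides $Mh\ell_\beta$ and $jh\ell_\beta$. As $\gcd(M,j)=1$, it divides $t_0$. The same holds for $\lambda+n\delta$. Thus these two vectors have equal contents, and their primitive parts are congruent modulo $N\Lambda$. So $b(\lambda+n\delta)=b(\lambda'+n\delta)$ for all $n$. If $n_1$ and $n_2$ are the first coordinates of $\lambda$ and $\lambda'$, this says that
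$$
q^{-n_1}\Phi_{Mh,\ell_\lambda}-q^{-n_2}\Phi_{Mh,\ell_{\lambda'}}=0.
$$

This is a polynomial equation for $u$. To see that its coefficient of $u^M$ is nonzero, we show that $e^\lambda$ occurs in $(\psi_h\xi^h)^M$ and that $e^{\lambda'}$ does not. If $\lambda'=Ms+\beta'$ as above, then $j\ell_\beta\equiv\ell_{\beta'}\bmod ML'$. For large $k$ this forces $j\ell_\beta=\ell_{\beta'}$, contrary to $\beta'^2=d$. In the same way, $\lambda=Ms+\beta'$ forces $s=s_0$ and $\beta'=\beta$. So the coefficient of $e^\lambda$ is $Ma(s_0)^{M-1}a(s_0+\beta)\neq0$.
\end{proof}

\begin{proposition}\label{prop:disc}
The series $u$ converges for $0<|q|<1$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:alg} and Puiseux's theorem, $u$ has a positive radius of convergence $r_0$. Moreover, it continues along every path in the unit disc that avoids a certain discrete set. Suppose that $r_0<1$. Then the set $\Sigma$ of singular points of $u$ on $|q|=r_0$ is finite and non-empty.

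Choose $s=(n,\ell,h)\in S$ with $\ell\neq0$, so that $\Phi_{h,\ell}=-a(s)q^nu$. Choose a prime $p\equiv1\bmod N$ such that $\ell\notin pL'$ and no quotient of two distinct points of $\Sigma$ is a $p$-th root of unity. By \eqref{eq:Hecke},
$$
\frac1p\sum_{\epsilon^p=1}\Phi_{h,\ell}(\epsilon q)=\Phi_{ph,\ell}(q^p).
$$
The left side is singular at the points of $\Sigma$. The right side is a polynomial in $u(q^p)$, so it is holomorphic for $0<|q|<r_0^{1/p}$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:mero}
The series $F$ defines a meromorphic function on $\cT$. Its poles lie on hyperplanes $(\delta,Z)=c$ with $\delta\in\Lambda\cap\partial\cC$. The series \eqref{eq:G} converges absolutely to $-\log(e^{-\rho}F)$ for $Y$ in a non-empty open set $\Omega\subset W$.
\end{proposition}
\begin{proof}
Write $F=a(0)+\sum_\delta F_\delta(e^\delta)$, where $\delta$ runs over the primitive vectors of $\Lambda\cap\partial\cC$ and $F_\delta(x)=\sum_{t\geq1}a(t\delta)x^t$. By Proposition \ref{prop:disc}, each $F_\delta$ is meromorphic for $|x|<1$. Up to sign there are only finitely many $F_\delta$, so $|a(t\delta)|\leq A^t$ for some $A\geq1$. Hence $|F_\delta(x)|\leq2A|x|$ for $|x|\leq1/(2A)$. Since $\sum_\delta|e^\delta|$ converges locally uniformly on $\cT$, the first two assertions follow.

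The series $F$ converges absolutely at $tY$ for large $t$. If $Y\in W$, then $\sum_{s\neq\rho}|a(s)e^{s-\rho}|$, evaluated at $tY$, tends to $0$ as $t\to\infty$, locally uniformly in $Y$. This gives the last assertion.
\end{proof}

We record the form which this takes in adapted coordinates. Put $\varepsilon=1/(4A)$, and note that $|a_m(\ell)|\leq A^m$. For real $z$ and $0<|\xi|\leq\varepsilon$ we therefore have
\begin{equation}\label{eq:bound}
F=\psi_0(q)+\sum_{m\geq1}\psi_m(\tau,z)\xi^m,\qquad \sum_{m\geq1}|\psi_m(\tau,z)\xi^m|\ll1+y^{-r/2},
\end{equation}
and the sum over $m\geq1$ is holomorphic near these points.

\begin{lemma}\label{lem:boundary}
Let $\mathcal U\subset V\otimes\CC$ be an open set containing a closed fundamental parallelepiped for $V/\Lambda'$. Then $F$ has no holomorphic extension to $\cT\cup\mathcal U$. If $F$ has poles in $\cT$, then it has no meromorphic extension either.
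\end{lemma}
\begin{proof}
Fix $Y\in\cC$. A holomorphic extension would bound $F(X+itY)$ as $t\to0$. By Parseval's identity $\sum|a(s)|^2$ would be finite, whereas $S$ contains infinite $\Gamma$-orbits.

Suppose that $F$ has a pole along $(\delta,Z)=c$, and let $X_0\in\Lambda'\cap\mathcal U$. Then $F$ has poles along the infinitely many hyperplanes $(g\delta,Z-X_0)=c$ with $g\in\Gamma$. They contain the points $X_0+cY/(g\delta,Y)$ of $\cT$, which tend to $X_0$. So the polar divisor is not locally finite at $X_0$.
\end{proof}

\section{The divisor of a replicable product}\label{sec:div}
Let $D\subset\cT$ be the set of zeros and poles of $F$. We call an irreducible component of $D$ \emph{flat} if it lies in a hyperplane $(\alpha,Z)=c$ with $0\neq\alpha\in\Lambda$, and \emph{curved} otherwise.

\subsection{Curved components are quadrics}
\begin{proposition}\label{prop:quadric}
Every curved component $E$ lies in a quadric $(Z-x)^2=R$ with $x\in\Lambda\otimes\QQ$ and $R\in\CC^\times$.
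\end{proposition}
\begin{proof}
\emph{Step 1: translations.} Let $V_E$ be the identity component of the closed group $\{x\in V:E+x=E\}$, and let $H_E=\{x\in V:E+x\subset D\}$. A compact subset of $\cT$ meets only finitely many components of $D$. Hence $H_E$ is a locally finite union of cosets of $V_E$. It contains $0$ and is stable under $\Lambda'$. It follows that $V_E$ is a rational subspace and that $H_E/(\Lambda'+V_E)$ is finite.

The tangent spaces of $E$ contain $V_E\otimes\CC$. Since $E$ is curved, the lattice $\Lambda_E=\Lambda\cap V_E^\perp$ has rank at least two. Choose a basis of $V$ consisting of rational vectors in $\partial\cC$. If $V_E^\perp$ is a plane, choose them outside $V_E^\perp$. We use coordinates adapted to any two of them. Then $\Lambda_E$ contains vectors $\lambda_1=(0,\ell_1,m_1)$ and $\lambda_2=(n_2,\ell_2,0)$ with $\ell_1,\ell_2\neq0$. Put $g_t(n,\ell,m)=(n/t,\ell,tm)$ for $t>0$.

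\emph{Step 2: rational boosts.} Let $p\neq p'$ be large primes congruent to $1$ modulo $N$, with $p/p'$ close to $1$, and let $g=g_{p/p'}$. We claim that $gE+x\subset D$ for some $x\in V$. Consider the set
$$
\mathcal A=\{(n,\ell,m)\in\Lambda:\ p\mid n,\ p'\mid m,\ \ell\notin pL'\cup p'L'\}.
$$
Applying \eqref{eq:Hecke} twice gives $b(g\lambda)=b(\lambda)$ for $\lambda\in\mathcal A$. Both $\mathcal A$ and $g\mathcal A$ are unions of cosets of $pp'\Lambda$ in $\Lambda$. Write their indicator functions as $\sum c_x\be(-(\lambda,x))$ and $\sum c'_x\be(-(\lambda,x))$, where $x$ runs over $(pp')^{-1}\Lambda'/\Lambda'$.

As $g$ is close to $1$, there is an open set of $Y\in\Omega$ with $gY\in\Omega$. In particular, if $\lambda\in\mathcal A$ and $b(\lambda)\ne0$, then $\lambda>0$ if and only if $g\lambda>0$. For such $Y$,
$$
\sum_xc_xG(Z+x)=\sum_{0<\lambda\in\mathcal A}b(\lambda)e^\lambda=\sum_xc'_xG(gZ+x).
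$$
Since $dG+dF/F$ is a constant form, differentiation gives an identity of meromorphic $1$-forms on all of $\cT$. Taking residues along $E$, we obtain
\begin{equation}\label{eq:res}
\sum_xc_x\ord_{E+x}F=\sum_xc'_x\ord_{gE+x}F.
\end{equation}
For large $p$ and $p'$, the finite set $H_E/(\Lambda'+V_E)$ has no nonzero element killed by $pp'$. So only the $x\in\Lambda'+V_E$ contribute on the left. These are the $x$ with $(x,\Lambda_E)\subset\ZZ$. The left side is therefore $\ord_EF$ times the density of $\mathcal A\cap\Lambda_E$ in $\Lambda_E$. This density is positive, because $p'\lambda_1+p\lambda_2\in\mathcal A$. Hence the right side of \eqref{eq:res} is nonzero, which proves the claim.

\emph{Step 3: passage to the limit.} By the prime number theorem for progressions, the quotients of large primes congruent to $1$ modulo $N$ are dense in $\RR_{>0}$. Also, $D$ is closed and $V/\Lambda'$ is compact. Hence for \emph{every} $t$ near $1$, some real translate of $g_tE$ is a component of $D$. There are only countably many components, so uncountably many $t$ give the same one.

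Let $P$ be the stabilizer of $E$ in $V\rtimes\SO^+(V)$. It is a closed subgroup. The elements of $P$ with linear part in $\{g_t\}$ form a Lie group with countably many components, and its image in $\{g_t\}$ is uncountable. So the image of $\operatorname{Lie}P$ in $\mathfrak{so}(V)=\bigwedge^2V$ contains the generator $\delta\wedge\delta'$ of $\{g_t\}$. This holds for every pair of basis vectors, so $\operatorname{Lie}P$ maps onto $\mathfrak{so}(V)$. The kernel $V_E$ is then a proper invariant subspace, and hence is zero.

By Whitehead's lemma $H^1(\mathfrak{so}(V),V)=0$. Therefore $P$ contains the group of Lorentz rotations about some point $x\in V$. At a smooth point $Z$ of $E$, the corresponding vector fields span the complex hyperplane $(Z-x)^\perp$. So this is the tangent space of $E$, and $(Z-x)^2$ is constant on $E$.

Finally, for $g\in\Gamma$ we have $E+gx-x=gE\subset D$. Since $H_E/\Lambda'$ is finite, a finite-index subgroup of $\Gamma$ fixes $x$ modulo $\Lambda'$. Thus $x$ is rational.
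\end{proof}

\subsection{The reflection principle}
By Proposition \ref{prop:iso} we have $\Delta F=0$, where $\Delta$ is the Laplace operator of $V$. The next lemma is the argument of \cite{Bor95,Bor96,WW23}, with complex parameters allowed.

\begin{lemma}\label{lem:refl}
Let $E$ be a component of the zero divisor of $F$. Suppose that $E$ lies in a hyperplane $(\alpha,Z)=c$ with $\alpha^2\neq0$, or in a quadric $(Z-x)^2=R$ with $x\in V$. Then $E$ has multiplicity one. Moreover $F=-F^*$ wherever both sides are defined, where respectively
$$
F^*(Z)=F\Big(Z-2\,\frac{(\alpha,Z)-c}{\alpha^2}\,\alpha\Big),\qquad
F^*(Z)=\Big(\frac{R}{(Z-x)^2}\Big)^{r/2}F\Big(x+\frac{R\,(Z-x)}{(Z-x)^2}\Big).
$$
In the first case $\alpha^2>0$, and in the second case $R>0$.
\end{lemma}
\begin{proof}
Let $\chi=0$ be the equation of $E$. Then $(\nabla\chi)^2\neq0$ on $E$, and
$$
\Delta(\chi^kH)=k(k-1)\chi^{k-2}(\nabla\chi)^2H+O(\chi^{k-1}).
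$$
So a nonzero solution of the wave equation vanishes at most simply on $E$. We take the branch of the power which equals $1$ on $E$. Then $F^*$ is again a solution, and $F+F^*$ vanishes to second order on $E$. The common domain of $F$ and $F^*$ is convex, so $F=-F^*$ there.

Thus $-F^*$ extends $F$, and the extension is holomorphic if $F$ is. If $\alpha^2<0$, then the reflection maps $V$ into $\cT$, so the domain of $F^*$ contains $V$. This contradicts Lemma \ref{lem:boundary}. In the second case the domain of $F^*$ is $x+R\cT$. It contains $E$, so $R$ is not a negative real number. If $R\notin\RR$, then it contains one of the real cones $x\pm\cC$, again contrary to Lemma \ref{lem:boundary}.
\end{proof}

\begin{lemma}\label{lem:flat}
Every flat component of the zero divisor is a component of $P_\alpha(e^\alpha)=0$ for some wall $\alpha^\perp$. In particular, it has the form $(\alpha,Z)=c$ with $c\in\QQ$.
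\end{lemma}
\begin{proof}
Let the component be $(\alpha,Z)=c$ with $\alpha$ primitive. By Lemma \ref{lem:refl}, $\alpha^2\geq0$. If $\alpha^2=0$, then the component is $\tau=\tau_0$ in adapted coordinates. This contradicts \eqref{eq:bound}, because a nonzero theta series does not vanish identically for fixed $\tau$.

So $\alpha^2>0$. Choose $Y_0\in\cC\cap\alpha^\perp$ on no wall other than possibly $\alpha^\perp$. Take a chamber whose closure contains $Y_0$, and apply \eqref{eq:facet} to it; here $P_\alpha=1$ if $\alpha^\perp$ is not a wall. After changing the sign of $\alpha$ if necessary, the value of $e^{-\rho'}F$ at $Z+itY_0$ tends to $\pm P_\alpha(e^\alpha)$ as $t\to\infty$. The component is stable under these translations, so $P_\alpha(e^\alpha)$ vanishes on it.
\end{proof}

\subsection{Existence of a curved zero}
\begin{proposition}\label{prop:exist}
The zero divisor of $F$ has a curved component.
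\end{proposition}
\begin{proof}
Suppose not. Choose adapted coordinates with $\psi_0\neq0$, and let $u=1/\psi_0$. Let $z$ be real, let $y=\im\tau$ be small, and suppose that $u(q)\neq0$. We claim that the function
$$
\xi\longmapsto uF=1+u\sum_{m\geq h}\psi_m(\tau,z)\xi^m
$$
has no zero for $|\xi|\leq\varepsilon$. By Lemma \ref{lem:flat}, a zero would come from a wall orthogonal to some $(n,\ell,m)$. If $m\neq0$, then \eqref{eq:height} gives $y'\ll y$, which contradicts $|\xi|\leq\varepsilon$. If $m=0$, then the function would vanish for all $\xi$. This proves the claim.

We apply Carath\'eodory's coefficient inequality to the logarithm of this function. By \eqref{eq:bound}, there is a constant $c$ with
$$
|u\,\psi_h(\tau,z)|\,\varepsilon^h\leq2\log\big(1+c|u|y^{-r/2}\big).
$$
The mean of $|\psi_h(\tau,z)|^2$ over real $z$ is $\sum_\ell|a_h(\ell)|^2e^{-2\pi y\ell^2/h}\gg y^{-r/2}$, because $a_h$ is periodic and nonzero. Hence $B=|u|y^{-r/4}$ satisfies
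$$
B\ll\log\big(1+cBy^{-r/4}\big)\leq\log(1+B)+\log\big(1+cy^{-r/4}\big).
$$
Therefore $|u|\ll y^{r/4}\log(1/y)$, and $u\to0$ uniformly as $|q|\to1$. By Proposition \ref{prop:disc}, $q^ku$ is holomorphic in the unit disc for some $k$. The maximum principle now gives $u=0$, which is absurd.
\end{proof}

\subsection{Modularity}
\begin{proof}[Proof of Theorem \ref{MTH3}]
By Propositions \ref{prop:quadric} and \ref{prop:exist} and Lemma \ref{lem:refl}, $F$ is anti-invariant in weight $r/2$ under an automorphism
$$
\sigma(Z)=x+R\,(Z-x)/(Z-x)^2
$$
of $\cT$, with $x$ rational and $R>0$. A polar component has the form $(\delta,Z-x)=c$ with $\im c\neq0$, and $\sigma$ maps it to the irreducible quadric $R(\delta,Z-x)=c(Z-x)^2$. This contradicts Proposition \ref{prop:mero}, so $F$ is holomorphic.

Take $v\in\Lambda'$ with $v^2\neq0,R$. Then $F$ vanishes on $(Z-x-v)^2=R$, and $\sigma$ maps this to a quadric with centre $x+Rv/(v^2-R)$. This centre is rational by Proposition \ref{prop:quadric}, so $R\in\QQ$. The argument applies to every curved component.

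Let $M$ be an even lattice of full rank in $(U\oplus\Lambda)\otimes\QQ$, and identify $Z$ with the isotropic vector $(1,Z,Z^2/2)$. The quadric $(Z-x)^2=R$ is orthogonal to the rational vector $(1,x,(x^2-R)/2)$ of norm $R$, and $\sigma$ is the reflection in this vector. Together with Lemmas \ref{lem:refl} and \ref{lem:flat}, this proves the assertion about the zeros.

The function $F$ is invariant in weight $r/2$ under the translations by $\Lambda'$ and under their conjugates by $\sigma$, up to sign if $r$ is odd. Both groups are rational, so finite-index subgroups of them preserve $M$. These subgroups are lattices in two opposite unipotent radicals. Hence they generate a Zariski dense subgroup of $\SO(M)$. By Theorem \ref{th:BM} it has finite index. Holomorphy at the cusps follows from Koecher's principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Theorems 1.4 and 1.5]{WW23}, a form as in Theorem \ref{MTH3} is reflective on a suitable lattice, and it exists only if $l\leq20$ or $l=26$. By \cite[Theorem 1.3]{LW26}, there are only finitely many reflective forms with simple zeros, up to scalars and conjugation. This proves (1). In (2) the denominator satisfies (C), and $\rho$ lies in the interior of the fundamental chamber. So $\rho^2<0$, and (R) fails by Proposition \ref{prop:iso}.
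\end{proof}

\section{The classification of formal hyperbolizations}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{MTH2}]
The function $\mu(n,\ell,m)=f(nm,\ell)$ satisfies (R), with $N$ the exponent of $L'/L$. So Theorem \ref{MTH3} applies. We use \eqref{eq:FJ} in the given coordinates, where $C$ is now a non-negative rational number. Then $\Phi_1=\phi$ and
\begin{equation}\label{eq:b}
b(n,\ell,m)=\sum_{j\mid(n,\ell,m)}j^{-1}f(nm/j^2,\ell/j).
\end{equation}

\emph{Step 1: $\phi$ is holomorphic on $\HH\times(L\otimes\CC)$.} The function $\psi_C$ is the product of a monomial, of $\prod(1-q^n)^{f(0,0)}$, and of the binomials $P_\alpha(e^\alpha)$ for the walls with $m=0$. So its zeros are simple, and they are the zeros of these binomials. By \eqref{eq:facet} for a chamber adjacent to $\alpha^\perp$, the part of $F$ on any line parallel to $\alpha$ is a polynomial multiple of $P_\alpha(e^\alpha)$. Hence $F$, and with it $\psi_{C+1}$, vanishes at the zeros of $\psi_C$. Thus $\phi=-\psi_{C+1}/\psi_C$ is holomorphic. The elliptic transformation law holds by assumption.

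\emph{Step 2: a common congruence subgroup.} Let $\Gamma^*$ be the group of $\gamma\in\SL_2(\ZZ)$ such that $\Phi_m|_m\gamma=\Phi_m$ for all $m$. Since $F$ is modular, all its Fourier--Jacobi coefficients are Jacobi forms of weight $r/2$, with one multiplier, for one subgroup of finite index. So $\Gamma^*$ has finite index.

If $C>0$, then all $\psi_{C+j}$ are theta series. If $C=0$, then $\psi_0$ does not depend on $z$, so $\psi_0=q^c\eta^{f(0,0)}$ for some $c$, and modularity forces $\psi_0=\eta^r$. In both cases each $\Phi_m$ is invariant under a congruence subgroup. Hence $\Gamma^*$ is an intersection of congruence subgroups. Having finite index, it is itself a congruence subgroup.

Let $N_0\geq1$ be minimal with $\gamma_0=\mat10{N_0}1\in\Gamma^*$. Modulo any integer, the matrices $\gamma_0$ and $\mat1101$ generate the image of $\Gamma_1(N_0)$; this is checked by elementary operations modulo prime powers. So $\Gamma_1(N_0)\subset\Gamma^*$.

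\emph{Step 3: $N_0=1$.} Suppose that a prime $p$ divides $N_0$. Separating the terms with $p\mid j$ in \eqref{eq:b}, we find
$$
b(pn,\ell,m)+p^{-1}b(n/p,\ell/p,m)=b(n,\ell,pm)+p^{-1}b(n,\ell/p,m/p),
$$
where $b$ is zero outside $U\oplus L'$. Equivalently,
$$
\Phi_m|_m\mat p001=p\,\Phi_{pm}(\tau,z)+\Phi_{m/p}(\tau,pz)-\sum_{j=0}^{p-1}\Phi_m|_m\mat1j0p,
$$
with $\Phi_{m/p}=0$ if $p\nmid m$. Every term on the right is invariant under $|_{pm}\gamma_0$, because
$$
\mat1j0p\gamma_0\mat1j0p^{-1}=\mat{1+jN_0}{\ -j^2N_0/p}{pN_0}{1-jN_0}\in\Gamma_1(N_0).
$$
Hence every $\Phi_m$ is invariant under $\mat p001\gamma_0\mat p001^{-1}=\mat10{N_0/p}1$. This contradicts the minimality of $N_0$. So $\Gamma^*=\SL_2(\ZZ)$, and $\phi$ is a weakly holomorphic Jacobi form.

Finally, $\mathbf B(\phi)=e^{\rho_\phi-\rho}F$. Both $\mathbf B(\phi)$ and $F$ are invariant up to constants under a finite-index subgroup of $\Gamma$. So this subgroup fixes $\rho_\phi-\rho$, and $\rho_\phi=\rho$.
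\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH1}]
Let $\cG$ be a formal hyperbolization of $\hat\fg$, and let $f(nm,\ell)$ be its super-multiplicities. They are even in $\ell$ and invariant under the Weyl group.

For an even root $\ell_0$ of $\fg$, the reflections in $(0,\ell_0,0)$ and $(1,\ell_0,0)$ compose to $T_v$ with $v=\pm2\ell_0/\ell_0^2$. These $v$ span a lattice of rank $r$. Let $L_0$ be its intersection with $L$, and extend $f$ by zero to $\ZZ\times L_0'$. By \eqref{eq:Eichler} with $m=1$, the number $f(n,\ell)$ depends only on $2n-\ell^2$ and $\ell+L_0$.

If $f(n,\ell)\neq0$ and $\ell^2>2n$, then $\alpha=(n,\ell,1)$ is a real root. Since $\delta=(1,0,0)$ is a root, $2(\alpha,\delta)/\alpha^2$ is an integer, and so $\alpha^2\leq2$.

Thus Theorem \ref{MTH2} applies to $L_0$, and it gives the first assertion. By (a), the $q^0$-term of $\phi$ is the adjoint supercharacter of $\fg$. By Theorem \ref{th:SWW}, $\fg$ with its levels is one of the $85$ algebras, and it is one of the $81$ if it is a Lie algebra. Conversely, the BKM superalgebras of Theorem \ref{th:SWW} satisfy (a), (b) and (c).
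\end{proof}

\section{Remarks and a question}\label{sec:remarks}

\begin{remark}\label{rem:necessary}
Condition (R) excludes no Borcherds product. Suppose that \eqref{eq:F} is the expansion of a Borcherds product, on any lattice and at any $0$-dimensional cusp. Taking logarithms in \cite[Theorem 13.3]{Bor98} gives $b(\lambda)=\sum_j j^{-1}c_j(\lambda/j)$, where each $c_j$ depends only on the norm and on the class modulo one fixed sublattice. So $b$ satisfies (R), and by M\"obius inversion so does $\mu$.
\end{remark}

\begin{remark}
Neither condition can be omitted. Without (C), the coefficients in Theorem \ref{MTH2} can be chosen freely. Without (c) in Definition \ref{def}, every simple $\fg$ would qualify. Indeed, adjoining the simple root $(-1,0,1)$ to $\hat\fg$ gives a Kac--Moody algebra which satisfies (a) and (b).
\end{remark}

If (c) is weakened to (R), then the super-denominator is still modular by Theorem \ref{MTH3}, but the list of affine algebras grows. For example, the cyclic permutation of the summands $E_8$ in $U\oplus3E_8$ defines a twisted denominator of the fake monster algebra. It is a Borcherds product of singular weight \cite{WW22}, and its part with $m=0$ is the rescaled denominator of $\hat E_8$, which is not among the $81$ algebras. We have not determined this longer list.

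\begin{question}
Which affine Lie algebras, twisted or untwisted, occur at the cusps of the finitely many products of Corollary \ref{cor}?
\end{question}

\end{document}
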